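# Scheduling Kalman filters at a finite rate: a causal Kadison–Singer theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Le Ny, Feron and Dahleh showed that a convex relaxation of sensor scheduling is tight when sensors can switch infinitely fast. We determine the price of switching at a finite rate. If the relaxed filter gains at most $\rho$ nats per measurement, with $\rho$ below an absolute constant, then a true schedule with the same per-step budget has error covariance at most $1+O(\sqrt\rho)$ times the relaxed one, in every direction and at every time. The bound does not depend on the dimension, the horizon, the dynamics or the number of sensors. Its order is optimal, and the schedule is found in polynomial time. The main tool is a Kadison–Singer theorem that controls all partial sums at once and holds under any matroid constraint.

## 1. Results

### 1.1 Sensor scheduling

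Consider a system in $\mathbb R^n$ with $m$ possibly vector-valued sensors:
$$X_{t+1}=A_tX_t+\text{noise},\qquad Y_{tj}=C_{tj}X_t+\text{noise}\qquad(1\le t\le T,\ 1\le j\le m).$$
The initial state and the noises are independent Gaussians. The noise in $Y_{tj}$ has covariance $V_{tj}\succ0$. Nothing else is assumed.

A *schedule* $\xi\in\{0,1\}^{T\times m}$ specifies which readings are taken. The problem of choosing it goes back to [2, 3]. Its convex relaxation allows *fractional schedules* $p\in[0,1]^{T\times m}$, in which $Y_{tj}$ is read with noise covariance $V_{tj}/p_{tj}$. For any nonnegative weights $p$, let $\Sigma_t(p)$ be the resulting Kalman error covariance after the readings at time $t$. Put
$$r_t=r_t(p)=\sum_j p_{tj}\operatorname{tr}\big(C_{tj}^\top V_{tj}^{-1}C_{tj}\Sigma_t(p)\big).$$
We show in Section 5 that $r_t\le\min(n,2I_t)$, where $I_t$ is the information, in nats, that the relaxed filter gains at time $t$.

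**Theorem 1.** There is an absolute constant $c_0$ such that the following hold for every system, every fractional schedule $p$ and every $\varepsilon\in(0,1]$.

**(a)** Some schedule $\xi$ uses at most $\lceil\sum_jp_{tj}+c_0r_t/\varepsilon\rceil$ sensors at each time $t$ and satisfies
$$\Sigma_t(\xi)\preceq(1+\varepsilon)\Sigma_t(p)\quad\text{for all }t.$$

**(b)** Let $k$ be an integer. Suppose $\sum_jp_{tj}\le k$ and $r_t\le\rho k$ for all $t$, where $0<\rho\le1/c_0$. Then some schedule $\xi$ uses at most $k$ sensors at each time and satisfies
$$\Sigma_t(\xi)\preceq(1+c_0\sqrt\rho)\,\Sigma_t(p)\quad\text{for all }t.$$

**(c)** There are weights $w\ge0$, with at most $\lceil c_0r_t/\varepsilon^2\rceil$ nonzero entries at each time $t$, such that $(1-\varepsilon)\Sigma_t(p)\preceq\Sigma_t(w)\preceq(1+\varepsilon)\Sigma_t(p)$ for all $t$.

All three can be computed in deterministic polynomial time. The orders $r_t/\varepsilon$ in (a) and $\sqrt\rho$ in (b) are optimal.

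The map $p\mapsto\Sigma_t(p)$ is matrix convex. So (b) gives a $(1+c_0\sqrt\rho)$-approximation for every convex, monotone, positively homogeneous cost, with $\rho$ read off from the relaxed optimum. Mean, peak and worst-direction error are examples. The case $k=1$ is included.

By König's lemma, the schedules in (a) and (b) also exist for $T=\infty$. By Riccati duality, the theorem also applies to actuator scheduling in linear-quadratic control.

Running times count real arithmetic operations, roots and symmetric eigendecompositions. The schedules are computed offline. The constants are large, and I have not optimized them.

### 1.2 The causal Kadison–Singer theorem

Let $B_1,\dots,B_N\succeq0$ be real matrices, called *items*, with times $\tau(i)\in\{1,\dots,T\}$. Write $\sum_{\le t}$ for a sum over the items with $\tau(i)\le t$. A *chain* is a sequence $0\prec G_0\preceq\dots\preceq G_T$.

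For an integer $q\ge1$, define the *leverage*
$$\ell_q(B\mid G)=\|G^{-1/2}BG^{-1/2}\|_q,$$
where $\|\cdot\|_q$ is the Schatten norm. It decreases in $G$, and $B\preceq\ell_q(B\mid G)\,G$. We write $\pm E\preceq H$ for $-H\preceq E\preceq H$.

**Theorem 2.** There is an absolute constant $c_2\ge1$ with the following property. Let $p$ lie in the base polytope of a matroid on the items. Let $G$ be a chain, and let the numbers $\kappa_i$ satisfy
$$c_2\,q\,\ell_q(B_i\mid G_{\tau(i)})\le\kappa_i\le1 .$$
Then the indicator vector $\xi$ of some basis satisfies
$$\pm\sum_{\le t}(\xi_i-p_i)B_i\preceq G_t+\sum_{\le t}\kappa_ip_iB_i\qquad\text{for all }t.$$
For partition matroids, $\xi$ is found in deterministic time polynomial in $q$ and the input size.

Taking $G=\varepsilon J$ and $\kappa_i=\varepsilon=\sqrt{c_2q\delta}$ gives a simpler form.

**Corollary 3.** Let $J$ be a chain with $\sum_{\le t}p_iB_i\preceq J_t$ and $\ell_q(B_i\mid J_{\tau(i)})\le\delta\le1/(c_2q)$. Then some basis satisfies
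$$\pm\sum_{\le t}(\xi_i-p_i)B_i\preceq2\sqrt{c_2q\delta}\;J_t\qquad\text{for all }t.$$

In particular, if $\sum p_iB_i\preceq I$ and $\operatorname{tr}B_i\le\delta\le 1/c_2$, then *every partial sum* of $\sum(\xi_i-p_i)B_i$ has norm $O(\sqrt\delta)$. Weaver's form of the Kadison–Singer problem concerns the final sum alone, for rank-one items and $p_i=1/2$.

### 1.3 The model of Le Ny, Feron and Dahleh

In [1], independent continuous-time plants share a set of sensors. At each instant, each sensor observes at most one plant and each plant is observed by at most one sensor. Put $B_{ij}=C_{ij}^\top V_{ij}^{-1}C_{ij}$. For a fractional matching $(p_{ij})$, let $\tilde\Sigma_i$ solve
$$\dot\Sigma=A_i\Sigma+\Sigma A_i^\top+W_i-\Sigma\Big(\sum_jp_{ij}B_{ij}\Big)\Sigma$$
from the initial covariance of plant $i$.

**Theorem 4.** Suppose $h\operatorname{tr}(B_{ij}\tilde\Sigma_i(t))\le\delta$ for all $t\ge0$ whenever $p_{ij}>0$, where $\delta>0$ is below an absolute constant. Then some policy that switches only at multiples of $h$ has
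$$\Sigma_i(t)\preceq(1+\varepsilon)\tilde\Sigma_i(t)\quad\text{for all }i\text{ and all }t\ge0,\qquad \varepsilon=O\big(\sqrt{\delta\log(1/\delta)}\big).$$
The implied constant is absolute. If $p$ solves the relaxation of [1] and the measurement costs are nonnegative, the policy can be chosen with long-run cost at most $1+\varepsilon$ times the lower bound of [1].

### 1.4 Previous work and what is new

**Scheduling.** The policies of [1] approach the lower bound as their period tends to zero. The error is linear in the period, but with a constant that depends on the system, and the policies subdivide each period further.

In discrete time, known results include bounds on the expected covariance of random schedules [4], greedy guarantees that depend on conditioning [5], rounding by covariance tracking [6], and exact integer programming [7]. The closest spectral guarantees are these.

- Allen-Zhu, Li, Singh and Wang [8] round a static experimental design within $1+\varepsilon$ when $k\gtrsim n/\varepsilon^2$. Theorem 1(b) is dynamic and replaces $n$ by $r_t$, which can be far below $1$.
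- Siami, Olshevsky and Jadbabaie [9] use sparsification and the Kadison–Singer theorem to approximate one Gramian with a small *average* number of actuators. They ask about a bound at each step and note that no constant suffices in general. Theorem 1 gives such a bound, for the whole Riccati trajectory.
- Online row sampling [10] approximates every prefix of a matrix sum. It reweights the rows and bounds only their total number.

**Kadison–Singer.** The bound on the final sum is due to Marcus, Spielman and Srivastava [11]. It was extended to higher rank by Cohen and by Brändén [12], to a variance form [13], to strongly Rayleigh measures [14], and to block-diagonal selectors [15]. For arbitrary matroids, pipage rounding gives bounds that grow logarithmically with the dimension [16].

Polynomial-time versions appeared in 2026 [17, 18, 19], and Kathuria [20] obtained $O(\sqrt{\delta\log 2r})$ for matrices of rank $r$ and norm at most $\delta$. Applied to the direct sum of all prefixes, that bound loses a factor $\sqrt{\log T}$.

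To my knowledge, three features of Theorem 2 are new: the control of all prefixes without loss, the measurement of error against a growing chain, and the arbitrary matroid constraint with no dependence on dimension.

**Method.** Section 2 signs many families of matrices at once, each at its own scale. It uses the resolvent barrier of [21] and the idea, from [17, 18], of holding a reserve that is concave in the fractional sign and proportional to a leverage. A dimension count then replaces the delicate analysis in those papers. Section 3 encodes all prefixes in a sequence of families whose errors decay geometrically.

## 2. Signing many families at once

**Lemma 5.** Let $A,A'\succeq0$ with $A\ne0$. The function $R\mapsto\ell_q(A\mid R)$ is smooth and convex on $R\succ0$. If $A'\preceq zR$ with $z\ge0$, then at $t=0$ the function $s(t)=\ell_q(A\mid R+tA')$ satisfies
$$0\le-s'\le zs,\qquad s''\le(q+1)z\,(-s').$$

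*Proof.* Write $A=UU^\top$ with $U$ of full column rank, and put $M(t)=U^\top(R+tA')^{-1}U\succ0$. Then $s^q=\operatorname{tr}M^q$, which gives smoothness. Convexity holds because inversion is matrix convex and $\|\cdot\|_q$ is convex and monotone on positive matrices.

Let $E=-M'(0)$. Expanding the inverse gives $0\preceq E\preceq zM$ and $M''\preceq2zE$. Since $-s^{q-1}s'=\operatorname{tr}(M^{q-1}E)$, the first claim follows. Differentiating again,
$$s^{q-1}s''\le\operatorname{tr}(M^{q-1}M'')+\sum_{a=0}^{q-2}\operatorname{tr}(M^aEM^{q-2-a}E).$$
In an eigenbasis of $M$, the summand is seen to be a convex function of real $a$, symmetric about $(q-2)/2$. So it is at most its value at $a=-1$. That value is at most $z\operatorname{tr}(M^{q-1}E)$, because $EM^{-1}E\preceq zE$. The right side is therefore at most $(q+1)z\operatorname{tr}(M^{q-1}E)$. ∎

For $x\in[-1,1]^N$ let $F(x)=\{i:|x_i|<1\}$. Call a polytope $\mathcal P\subseteq[-1,1]^N$ *flexible* if $0\in\mathcal P$ and, for each $x\in\mathcal P$, the smallest face containing $x$ has dimension at least $|F(x)|/2$. The cube is flexible.

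**Lemma 6.** Let $\mathcal P$ be flexible. For $b$ in a finite set, let $A_{b1},\dots,A_{bN}\succeq0$ satisfy $\sum_i\|A_{bi}\|_qA_{bi}\preceq v_bI$, where $v_b>0$. Let $\theta_b>0$ with $\sum_b\theta_b\le1$. Then some $x\in\mathcal P\cap\{\pm1\}^N$ satisfies
$$\Big\|\sum_ix_iA_{bi}\Big\|\le128\sqrt{qv_b/\theta_b}\qquad\text{for every }b.$$

*Proof.* Rescale so that $v_b=1$. Then $\|A_{bi}\|\le1$. Replace each family by two copies with signs $\sigma_b=\pm1$, halving $\theta_b$. With the new weights, put $\beta_b=900q/\theta_b$. Since $90\sqrt2<128$, it suffices to achieve
$$\sum_i\sigma_bx_iA_{bi}\succeq-3\sqrt{\beta_b}\,I\qquad\text{for all }b.\tag{1}$$

**States.** A state consists of a point $x\in\mathcal P$, numbers $w_{bi}\in[-1,\sigma_bx_i]$, and a set of *live* pairs $(b,i)$. A live pair has $|x_i|<1$, $w_{bi}>-1$ and $A_{bi}\neq0$. Every other pair has $|x_i|=1$ or $w_{bi}=-1$. Define
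$$R_b=3\sqrt{\beta_b}\,I+\sum_iw_{bi}A_{bi},\qquad s_{bi}=\ell_q(A_{bi}\mid R_b),$$
$$g_{bi}=\sigma_bx_i-w_{bi}-\beta_b(2-x_i^2)s_{bi}.$$
We require $R_b\succ0$ for all $b$, and $g_{bi}>0$ for live pairs. Any state with $F(x)=\emptyset$ gives (1), because $w_{bi}\le\sigma_bx_i$.

Start at $x=0$. Put $w_{bi}=-1$ if $A_{bi}=0$, and otherwise
$$w_{bi}=\max\Big\{-1,\ -\tfrac43\sqrt{\beta_b}\,\|A_{bi}\|_q-\tfrac1N\Big\}.$$
The pairs with $w_{bi}>-1$ are live. Then $R_b\succeq(\frac53\sqrt{\beta_b}-1)I\succeq\frac32\sqrt{\beta_b}\,I$, and hence $g_{bi}\ge1/N$ for live pairs.

A direction $(h,u)$ is *admissible* if $h$ moves $x$ within its smallest face and $u$ moves only live coordinates of $w$. Let
$$\Phi=\sum_b\operatorname{tr}R_b^{-1}+\sum_{\text{live}}1/g_{bi}.$$

**Claim.** If $F=F(x)\ne\emptyset$, then either $\partial\Phi/\partial w_{bj}\le0$ for some live pair, or $\Phi$ has nonpositive second derivative in some nonzero admissible direction.

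Suppose all these partial derivatives are positive. Fix $b$ and drop it from the notation. Sums below are over live $i$, and $\partial_j=\partial/\partial w_j$. Freeze the numbers $\pi_i=g_i^{-2}$ and $\psi_i=2-x_i^2\ge1$ at their current values, and set
$$f(w)=\operatorname{tr}R^{-1}+\beta\sum_i\pi_i\psi_is_i .$$
Since $\partial_j\Phi=\pi_j+\partial_jf$, we have
$$-\partial_jf\le\pi_j.\tag{2}$$

Consider the admissible directions along which every live $g_{bi}$, in every family, has zero derivative. There is one equation for each live coordinate, so these directions form a space $\mathcal V$ of dimension at least $|F|/2$.

Let dots denote derivatives along a direction in $\mathcal V$. Family $b$ contributes
$$\ddot f+\beta\sum_i\pi_i\big(-2s_ih_i^2-4x_ih_i\dot s_i\big)$$
to $\ddot\Phi$. The equation $\dot g_i=0$ reads
$$u_i=(\sigma+2\beta x_is_i)h_i-\beta\psi_i\dot s_i.$$
From $g_i>0$ and $w_i\ge-1$ we get $\beta\psi_is_i\le2$. Hence $u_i^2\le50h_i^2+8\dot s_i^2/s_i^2$, and
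$$-2s_ih_i^2-4x_ih_i\dot s_i\le-s_ih_i^2+\frac{4\dot s_i^2}{s_i}\le-\frac{s_iu_i^2}{50}+\frac{5\dot s_i^2}{s_i}.$$
The contribution of family $b$ is therefore at most $H_b(u)-U_b(u)$, where
$$H_b(u)=\ddot f+5\beta\sum_i\pi_i\frac{\dot s_i^2}{s_i},\qquad U_b(u)=\frac\beta{50}\sum_i\pi_is_iu_i^2 .$$

Both are quadratic forms in $u$ alone, and $H_b$ is positive semidefinite. We bound its diagonal using Lemma 5 with $z=s_j$. The lemma also covers $\operatorname{tr}R^{-1}=\ell_1(I\mid R)$, and it gives
$$\partial_j^2f\le(q+1)s_j(-\partial_jf),$$
$$\beta\sum_i\pi_i\frac{(\partial_js_i)^2}{s_i}\le s_j\,\beta\sum_i\pi_i(-\partial_js_i)\le s_j(-\partial_jf).$$
By (2), the $j$th diagonal entry of $H_b$ is at most $7q\,\pi_js_j$.

So the trace of $H=\sum_bH_b$, relative to the inner product $U=\sum_bU_b$, is at most
$$|F|\sum_b350q/\beta_b<|F|/2.$$
If $\mathcal V$ contains a nonzero direction with $u=0$, that direction proves the claim. Otherwise the projection of $\mathcal V$ to the $u$-coordinates has dimension at least $|F|/2$. A $U$-orthonormal basis of this projection must then contain a vector with $H(u)<U(u)$. The claim follows.

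**Descent.** Put
$$\Psi=\Phi-\sum_ix_i^2-\sum_{b,i}(w_{bi}+2)^2.$$
By the claim, some unit admissible direction has $\dot\Psi\le-2$, or has both $\dot\Psi\le0$ and $\ddot\Psi\le-2$. We find it from the gradient or the restricted Hessian.

In what follows, "polynomial" refers to $N$, $q$, the total dimension and $\max_b1/\theta_b$. As long as $\Psi$ is at most its initial value, $\Phi$ is polynomially bounded, and hence so are $\|R_b^{-1}\|$ and the live $1/g_{bi}$.

Consider the matrices $M$ from the proof of Lemma 5. Their derivatives up to order three in a unit direction lie between $\pm\mathrm{poly}\cdot M$. By Hölder's inequality, the corresponding derivatives of $s_{bi}$ are at most $\mathrm{poly}\cdot s_{bi}$ in size. So there is a polynomial $\Lambda$ with the following property: within distance $1/\Lambda$ of the current point, the inequalities $R_b\succ0$ and $g_{bi}>0$ persist, and the first three derivatives of $\Psi$ are bounded by $\Lambda$.

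Move a distance $1/\Lambda$ in the chosen direction. Stop early if $x$ reaches the boundary of its face or a live $w_{bi}$ reaches $-1$. Then remove from the live set all pairs with $|x_i|=1$ or $w_{bi}=-1$. The result is again a state.

By Taylor's theorem, $\Psi$ never increases, and a full step lowers it by at least $1/(2\Lambda^2)$. An early stop lowers the dimension of the face or the number of live pairs. Since $|\Psi|$ is polynomially bounded, we reach $F(x)=\emptyset$ in polynomially many steps. ∎

This algorithm uses $\mathcal P$ only to find the smallest face containing a point and the exit point of a ray. Both tasks are immediate for the polytopes that arise below from partition matroids.

## 3. All prefixes at once

**Lemma 7.** There is an absolute constant $c_1\ge1$ with the following property. Let $\mathcal P$ be flexible and let $G$ be a chain. Suppose that
$$\lambda_i\ge\ell_q(B_i\mid G_{\tau(i)}),\qquad D_t:=G_t-G_{t-1}\succeq\sum_{\tau(i)=t}\lambda_iB_i .$$
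Then some $x\in\mathcal P\cap\{\pm1\}^N$ satisfies $\pm\sum_{\le t}x_iB_i\preceq c_1\sqrt q\,G_t$ for all $t$.

A prefix sum tests the signed items against a path that is constant up to time $t$ and zero afterwards. We will control all paths that vary at rate $K$, for $K=1,2,4,\dots$, and then assemble the sharp cutoff from these scales.

*Proof.* Write $|z|_t^2=z^\top G_tz$, and factor $D_t=E_tE_t^\top$ with $E_t$ square. A *path* is a tuple of vectors $\omega=(z_0,u_1,v_1,\dots,u_T,v_T)$. It determines, linearly,
$$f_t=z_{t-1}+G_{t-1}^{-1}E_tu_t,\qquad z_t=f_t+G_t^{-1}E_tv_t,\qquad y_t=E_t^\top f_t .$$
For $K\ge1$ define the positive definite form
$$Q_K(\omega)=\frac{|z_0|_0^2}K+\sum_tQ_{K,t},\qquad Q_{K,t}=|y_t|^2+\frac{|u_t|^2+|v_t|^2}{K^2}+\frac{|z_t-f_t|_t^2}K .$$
Expanding squares gives
$$|f_t|_t^2\le|z_{t-1}|_{t-1}^2+2\langle y_t,u_t\rangle+|y_t|^2,\tag{3}$$
$$|z_t|_t^2=|f_t|_t^2+2\langle y_t,v_t\rangle+|z_t-f_t|_t^2,\tag{4}$$
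with equality in (3) when $u_t=0$. So both $|f_t|_t^2$ and $|z_t|_t^2$ are at most $|z_{t-1}|_{t-1}^2+3KQ_{K,t}$. Summing,
$$|f_t|_t^2\le3K\,Q_K(\omega)\qquad\text{for all }t.\tag{5}$$

**Choosing the signs.** Let $L\ge1$ be least with $2^L\ge N^2$. For $0\le b<L$ and $K=2^b$, let $A_{bi}$ be the matrix of the form $\omega\mapsto f_{\tau(i)}^\top B_if_{\tau(i)}$ in a $Q_K$-orthonormal basis.

By (5), $\|A_{bi}\|_q\le3K\lambda_i$. Also $\sum_i\lambda_iA_{bi}\preceq I$, because
$$\sum_i\lambda_if_{\tau(i)}^\top B_if_{\tau(i)}\le\sum_t|y_t|^2\le Q_K(\omega).$$
Apply Lemma 6 with $v_b=3\cdot2^b$ and $\theta_b=1/((b+1)(b+2))$. It gives a sign vector $x\in\mathcal P$ such that the form $\Delta(\omega)=\sum_ix_if_{\tau(i)}^\top B_if_{\tau(i)}$ satisfies
$$|\Delta(\omega)|\le e_b\,Q_{2^b}(\omega),\qquad e_b=128\sqrt{3q\,2^b(b+1)(b+2)},\tag{6}$$
for all paths and all $b<L$.

**Pasts and futures.** Fix $t$ and a vector $z$ with $|z|_t=1$. A *past* is a path up to time $t$ with $z_t=z$. A *future* is a choice of $(u_s,v_s)_{s>t}$, started from $z_t=z$. Any past can be joined to any future. The forms split accordingly as $Q_K=Q_K^-+Q_K^+$ and $\Delta=\Delta^-+\Delta^+$.

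Define the future $\omega_K^+$ by $u_s=-Ky_s$ and $v_s=0$. Explicitly,
$$z_s=f_s=(G_{s-1}+KD_s)^{-1}G_{s-1}z_{s-1}.$$
By (3), $|z_s|_s^2\le|z_{s-1}|_{s-1}^2-K|y_s|^2$. Since $Q_{K,s}=2|y_s|^2$,
$$Q_K^+(\omega_K^+)\le2/K.\tag{7}$$

For $K\ge2$, define the past $\omega_K^-$ by $u_s=0$ and $v_s=Ky_s$. Explicitly, going backwards from $z_t=z$,
$$z_{s-1}=f_s=(G_s+KD_s)^{-1}G_sz_s.$$
By (3) and (4), $|z_s|_s^2\ge|z_{s-1}|_{s-1}^2+KQ_{K,s}$, and $|f_s|_s\le|z_s|_s\le1$. Hence
$$Q_K^-(\omega_K^-)\le1/K.\tag{8}$$
For $K=1$, let $\omega_1^-$ be the constant past, with $z_0=z$ and $u=v=0$. It also satisfies (8), and
$$\Delta^-(\omega_1^-)=\sum_{\le t}x_i\,z^\top B_iz$$
is the quantity we must bound.

**Telescoping.** Let $K=2^b$ with $b<L$. Attach the same future $\omega_K^+$ to both $\omega_K^-$ and $\omega_{2K}^-$. Using (6), (7), (8) and $Q_K^-\le4Q_{2K}^-$, we get
$$|\Delta^-(\omega_K^-)-\Delta^-(\omega_{2K}^-)|=|\Delta(\omega_K^-,\omega_K^+)-\Delta(\omega_{2K}^-,\omega_K^+)|\le\frac{7e_b}K .$$

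For $K=2^L$, each term $a_i=f_{\tau(i)}^\top B_if_{\tau(i)}$ of $\Delta^-(\omega_K^-)$ satisfies $a_i\le\lambda_i$, since $|f_s|_s\le1$. It also satisfies $\lambda_ia_i\le1/K$, by (8). So $a_i\le K^{-1/2}\le1/N$, and $|\Delta^-(\omega_K^-)|\le1$. Altogether,
$$|\Delta^-(\omega_1^-)|\le1+7\sum_{b\ge0}2^{-b}e_b\le c_1\sqrt q .\qquad∎$$

For example, let $\tau(i)=i$ and $\sigma^2=\|\sum_i\|B_i\|_qB_i\|$. Take $\lambda_i=\|B_i\|_q/\sigma$ and $G_t=\sigma I+\sum_{i\le t}\lambda_iB_i$. We obtain signs with
$$\max_t\Big\|\sum_{i\le t}x_iB_i\Big\|\le2c_1\sqrt q\;\Big\|\sum_i\|B_i\|_qB_i\Big\|^{1/2}.$$
With $q=1$ and $q=\lceil\log2r\rceil$, this extends the signing bounds of [13, 19, 20] to all prefixes, up to constants.

## 4. Proof of Theorem 2

Let $\mathcal B$ be the base polytope of the matroid. We first record a standard property of it.

Fix a positive integer $M$. Let $\mathcal Q$ be a box, each of whose sides is either a single multiple of $1/M$ or an interval between consecutive multiples. Then for $y\in\mathcal B\cap\mathcal Q$:

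> $(*)$ The smallest face of $\mathcal B\cap\mathcal Q$ containing $y$ has dimension at least half the number of coordinates of $y$ that are not multiples of $1/M$.

Indeed, by uncrossing [22, Chapter 5], the rank constraints that are tight at $y$ are spanned by those of a nested sequence of sets ending in the ground set. So the directions of the face are the vectors that are supported on the off-grid coordinates and sum to zero on each difference of consecutive sets. On each difference, $y$ has an integer sum. The difference therefore contains either no off-grid coordinate or at least two, which proves $(*)$.

We round one binary digit at a time, as in [23], while tracking
$$S_t(p)=\sum_{\le t}p_iB_i,\qquad H_t(p)=G_t+\sum_{\le t}\kappa_ip_iB_i .$$
Say that a change of $p$ has *size* $\eta$ if, for every $t$, it changes both $S_t$ and $H_t$ by matrices between $\pm\eta H_t$, with $H_t$ evaluated before the change.

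Let $L$ be least with $2^L\ge4N$. Move $p$ to a vertex of $\mathcal B\cap\mathcal Q$, where $\mathcal Q$ is a box of mesh $2^{-L}$ containing $p$. By $(*)$, all coordinates become multiples of $2^{-L}$. Since $B_i\preceq G_{\tau(i)}$, this change has size $1/4$.

Now suppose all coordinates are multiples of $a=2^{-l}$, with $l\ge1$. Let $O$ index the odd multiples. By $(*)$ with $M=2^{l-1}$, the polytope
$$\mathcal P=\{x\in[-1,1]^O:\ p+ax\in\mathcal B\}$$
is flexible. Put $\gamma=\sqrt{2a/(c_2q)}$. We apply Lemma 7 to the items $a(B_i\oplus\kappa_iB_i)$ for $i\in O$, with the chain $\gamma(H_t\oplus H_t)$ and with $\lambda_i=\gamma\kappa_i$. Its two hypotheses hold:

- Since $H_t\succeq G_t$, the leverage of item $i$ is at most $2a\kappa_i/(\gamma c_2q)=\lambda_i$.
- Since $p_i\ge a$ on $O$, we have $H_t-H_{t-1}\succeq\sum_{i\in O,\,\tau(i)=t}a\kappa_iB_i$. Together with $\kappa_i\le1$, this gives the increment condition.

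With the resulting signs, $p+ax$ lies in $\mathcal B$ and its coordinates are multiples of $2a$. The change has size $c_1\sqrt{2a/c_2}$.

After the steps $l=L,\dots,1$, we have an integer point of $\mathcal B$, which is a basis. Take $c_2=(14c_1)^2$. Then the sizes of all changes sum to less than $1/2$. So $H_t$ never exceeds $e^{1/2}$ times its original value, and the total change of $S_t$ lies between $\pm\frac12e^{1/2}$ times the original $H_t$. Since $e^{1/2}<2$, the theorem follows. ∎

For scheduling we need only *group constraints*. The items are divided into groups, and from each group we select at most $\lceil\sum p_i\rceil$ items, with equality if the sum is an integer. To obtain this, add to each group a zero item that completes its sum to an integer, and use the partition matroid.

## 5. Proof of Theorem 1

Take all means to be zero. Write $X_t=L_tZ$, where $Z$ is a standard Gaussian vector that collects the initial state and all process noise. The item $i=(t,j)$ has time $t$ and matrix
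$$B_i=L_t^\top C_{tj}^\top V_{tj}^{-1}C_{tj}L_t.$$
Gaussian conditioning gives
$$\Sigma_t(p)=L_tJ_t(p)^{-1}L_t^\top,\qquad J_t(p)=I+\sum_{\le t}p_iB_i.\tag{9}$$

Write $J_t=J_t(p)$ and $\lambda_i=\ell_1(B_i\mid J_{\tau(i)})$. Then
$$r_t=\sum_{\tau(i)=t}p_i\lambda_i=\operatorname{tr}(I-J_t^{-1}J_{t-1}).$$
The last matrix has rank at most $n$ and eigenvalues in $[0,1)$. Hence $r_t\le n$ and $r_t\le\log\det J_t-\log\det J_{t-1}=2I_t$, as stated in Section 1.

Discard the items with $p_iB_i=0$.

**Part (a).** We select items of high leverage more often, while counting only part of their information. Put $\eta=\varepsilon/2$, $y_i=c_2\lambda_i/\eta$, and
$$p_i'=(1+4y_i)p_i,\qquad B_i'=\frac{B_i}{1+2y_i},\qquad\kappa_i=\frac{y_i}{1+2y_i}.$$
Select every item with $p_i'\ge1$. To the others, apply Theorem 2 with data $p',B',\kappa$, with $q=1$ and $G=\eta J$, and with one group for each time.

Since $(1+y)(1+4y)\ge(1+2y)^2$, we have $(1-\kappa_i)p_i'B_i'\succeq p_iB_i$. So, summing over these remaining items,
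$$\sum_{\le t}\xi_iB_i\succeq\sum_{\le t}\xi_iB_i'\succeq\sum_{\le t}(1-\kappa_i)p_i'B_i'-\eta J_t\succeq\sum_{\le t}p_iB_i-\eta J_t .$$
Thus $J_t(\xi)\succeq(1-\eta)J_t$, and (9) gives $\Sigma_t(\xi)\preceq(1+\varepsilon)\Sigma_t(p)$. The number of items selected at time $t$ is at most
$$\Big\lceil\sum_{\tau(i)=t}p_i'\Big\rceil\le\Big\lceil\sum_jp_{tj}+8c_2r_t/\varepsilon\Big\rceil .$$

**Part (b).** Take $c_0=32c_2$ and $\varepsilon=\sqrt{8c_2\rho}\le1/2$. Let $\tilde p=(1-\varepsilon)p$. Then $J_t(\tilde p)\succeq(1-\varepsilon)J_t$, so $r_t(\tilde p)\le r_t(p)$.

Apply (a) to $\tilde p$. The schedule uses at most $\lceil(1-\varepsilon)k+8c_2\rho k/\varepsilon\rceil=k$ sensors at each time. Its covariance is at most
$$\frac{1+\varepsilon}{1-\varepsilon}\,\Sigma_t(p)\preceq(1+4\varepsilon)\Sigma_t(p)\preceq(1+c_0\sqrt\rho)\Sigma_t(p).$$

**Part (c).** Let $\delta=\varepsilon^2/(16c_2)$. Keep the weight $p_i$ whenever $p_i\lambda_i\ge\delta$. To the other items, apply Corollary 3 with $q=1$, matrices $\delta B_i/\lambda_i$, fractions $p_i\lambda_i/\delta$, and one group for each time. Give each selected item the weight $\delta/\lambda_i$.

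At most $\lceil r_t/\delta\rceil$ weights at time $t$ are nonzero, and $\pm(J_t(w)-J_t)\preceq\frac\varepsilon2J_t$. Now use (9).

**Optimality.** Fix integers $k,d\ge1$. Take $2k$ independent static plants in $\mathbb R^{d+1}$, each with prior covariance $I$. At time $t\le d$, each plant has one scalar sensor, with unit noise and measurement vector $a_t=(e_0+e_t)/\sqrt{2d}$.

The fractional schedule $p\equiv1/2$ has budget $k$. It satisfies $r_t\le k/d$ and $J_d(p)\preceq\frac32I$.

Suppose a schedule uses at most $k+k/(2\sqrt d)$ sensors per step. For the least observed plant, the signs $\sigma_t=2\xi_t-1$ satisfy $\sum_t\sigma_t\le\sqrt d/2$. In that plant take $z=e_0-d^{-1/2}\sum_t\sigma_te_t$. Then $z^\top J_d(p)z\le3$, while
$$z^\top\big(J_d(\xi)-J_d(p)\big)z=\frac1{4d}\Big[\Big(1+\frac1d\Big)\sum_t\sigma_t-2\sqrt d\Big]\le-\frac1{4\sqrt d}.$$
Here $\Sigma_d=J_d^{-1}$. So $\Sigma_d(\xi)\preceq(1+\varepsilon)\Sigma_d(p)$ fails for $\varepsilon=\sqrt\rho/12$, where $\rho=1/d$. It fails even though we allowed $k/(2\sqrt d)\ge r_t/(24\varepsilon)$ extra sensors per step. This proves both optimality claims. ∎

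Some upper bound on $\rho$ is needed in (b). Take one time step, $k+1$ independent scalar plants with unit prior variance, and sensors whose noise tends to zero. The uniform fractional schedule has $r_1<k+1$ and vanishing error. Every true schedule leaves one plant unobserved. So no finite factor is possible for any $\rho>1$.

## 6. Matching constraints and continuous time

**Lemma 8.** Suppose the items at each time are the edges of a bipartite graph between plants and sensors, and $p$ is a fractional matching at each time. Let $J_0\succ0$ have one diagonal block per plant, and let each $B_e$ be supported on the block of its plant. Put $J_t(p)=J_0+\sum_{\le t}p_eB_e$.

If $\ell_1(B_e\mid J_{\tau(e)}(p))\le\delta$ for all $e$, with $\delta$ below an absolute constant, then one can choose a matching at each time so that
$$\pm\big(J_t(\xi)-J_t(p)\big)\preceq O\big(\sqrt{\delta\log(1/\delta)}\big)J_t(p)\qquad\text{for all }t.$$

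*Proof.* We again round digit by digit, cutting alternating paths into short pieces as in [24]. First round $p$ down to multiples of some $2^{-L}\le1/N$. This changes $J_t$ by at most $\delta J_t$.

Suppose all values are multiples of $a=2^{-l}$, with $l\ge1$, and the current chain $J$ is within a factor $2$ of the original. Then $aB_e$ has leverage at most $\eta=2a\delta$. Put $R=\lceil\eta^{-1/2}\rceil$.

At each time, consider the edges whose values are odd multiples of $a$. Decompose them into simple cycles and paths, by first removing cycles and then removing leaf-to-leaf paths. A vertex is the end of at most one path, and only if it has odd degree in this edge set.

*Cutting.* Along each path or cycle, mark consecutive runs of $R$ edges, leaving fewer than $R$ edges unmarked. Apply Corollary 3 with $q=1$, the runs as groups, matrices $aB_e$ and fractions $1/R$. It picks one edge in each run, and the picked edges satisfy
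$$\sum_{\le t}aB_e\preceq\big(1/R+2\sqrt{c_2\eta}\big)J_t.$$
Lower the picked edges by $a$. The remaining edges form paths and even cycles with fewer than $3R$ edges each.

*Alternating.* Split each remaining piece into its two alternating matchings $U$ and $U'$. Form a group of two items, $2a\sum_{e\in U}B_e$ and $2a\sum_{e\in U'}B_e$, each with fraction $1/2$.

The edges of a matching lie in distinct blocks. So for $q=\lceil\log3R\rceil$, these items have $\ell_q$-leverage at most $2\eta(3R)^{1/q}\le6\eta$. Corollary 3 picks one matching from each piece, with error $O(\sqrt{\eta\log(1/\eta)})J_t$. Raise the picked matching by $a$ and lower the other by $a$.

All values are now multiples of $2a$. Two consecutive edges of a path or cycle are never both raised. So the load of a vertex can grow only at the end of an original path, and only by $a$. The load there was an odd multiple of $a$, hence at most $1-a$. Thus we still have a fractional matching.

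Over all steps, $\eta$ takes values among $\delta,\delta/2,\delta/4,\dots$. The errors therefore sum to $O(\sqrt{\delta\log(1/\delta)})$. For small $\delta$, this also maintains the assumed factor $2$. ∎

*Proof of Theorem 4.* Fix a horizon of $T$ slots of length $h$. Replace continuous observation by $\nu$ equally spaced samples per slot, each with noise covariance $\nu V_{ij}/h$. As $\nu\to\infty$, the sampled Kalman covariances converge uniformly on $[0,Th]$ to the solutions of the Riccati differential equations. This holds for $p$ and for each of the finitely many policies that are constant on slots.

Use the representation (9), with one block per plant. For $p_{ij}>0$, let the item $(t,i,j)$ be the total information from the samples of plant $i$ taken by sensor $j$ in slot $t$. Conditioning on the rest of the slot only decreases covariances. So the leverage of this item is at most a Riemann sum for $\int\operatorname{tr}(B_{ij}\tilde\Sigma_i)$ over the slot, plus $o(1)$. This is at most $2\delta$ for large $\nu$.

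To track measurement costs, add one scalar coordinate to each plant's block. In this coordinate, each item equals its cost for one slot. Choose the initial value independent of $T$ and $\nu$, and large enough that all leverages remain at most $3\delta$.

Lemma 8 now gives a policy with relative error $\varepsilon'=O(\sqrt{\delta\log(1/\delta)})$ at the ends of slots. Since $\sum_jp_{ij}\le1$, we also have $J_t(p)-J_{t-1}(p)\preceq3\delta J_t(p)$. At any instant of slot $t$, the policy's information matrix is therefore at least
$$J_{t-1}(\xi)\succeq(1-\varepsilon')(1-3\delta)J_t(p),$$
while the relaxed information matrix is at most $J_t(p)$. This gives the covariance bound at all sample times. The scalar coordinates bound the cumulative measurement cost by $1+\varepsilon'$ times the relaxed cost, plus a constant.

One policy recurs for infinitely many $\nu$, and it satisfies these bounds in continuous time on $[0,Th]$. König's lemma gives a policy that satisfies them on $[0,\infty)$.

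Finally, for optimal $p$, the matrices $\tilde\Sigma_i(t)$ converge to covariances that attain the lower bound, by [1, Section 4.3]. This gives the statement about long-run cost. ∎
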